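\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathcal U}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\title{Real-analytic Denjoy counterexamples on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the circle, analyticity excludes wandering intervals, even when critical points are allowed. We show that it does not exclude wandering domains on any torus of higher dimension. We construct a real-analytic diffeomorphism of the $2$-torus which is obtained from a minimal translation by blowing up exactly one orbit into closed discs. It can be taken arbitrarily close to the identity on an arbitrarily wide complex strip. This settles the wandering domain problem of Norton and Sullivan \cite{NS} in the analytic category. The mechanism is the anti-diagonal form of the charts in a renormalization scheme without periodic points, which resembles that of the homoclinic return maps used by Kiriki, Li, Nakano and Soma \cite{KLNS}.
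\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Poincar\'e asked whether an analytic circle diffeomorphism with irrational rotation number can have a wandering interval, and Denjoy \cite{De} proved that class $\mathcal C^2$ already makes this impossible. This paper answers the same question for \emph{real-analytic} diffeomorphisms of the torus $\T^d=\R^d/\Z^d$ with $d\geq2$.

A diffeomorphism $f$ of $\T^d$ is \emph{semi-conjugate} to the translation by $\omega$ if there is a continuous map $h:\T^d\to\T^d$, homotopic to the identity, such that
\begin{equation}\label{eq:semi}
h(f(z))=h(z)+\omega\quad\text{for all }z\in\T^d .
\end{equation}
The sets $h^{-1}(q)$ are called \emph{fibers}. A \emph{wandering domain} is a non-empty connected open set whose iterates are pairwise disjoint. If the translation is minimal, then every component of the interior of a fiber is a wandering domain. Following Norton and Sullivan \cite{NS}, we say that $f$ has \emph{Denjoy type} if the translation is minimal and the set of $q$ whose fiber is not a single point is non-empty and countable.

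Norton and Sullivan asked whether one can blow up one or more orbits of a minimal translation of $\T^2$ and obtain a smooth diffeomorphism with wandering domains. They left open even the existence of a $\mathcal C^3$-diffeomorphism of Denjoy type. To our knowledge, the most regular published examples with wandering domains are those of McSwiggen \cite{Mc1,Mc2}, which are of class $\mathcal C^{d+1-\epsilon}$ on $\T^d$. For this reason $\mathcal C^{d+1}$ was proposed as the natural class for a higher dimensional Denjoy theorem, see \cite{Na}. Such theorems are known when the domains are round, or have bounded geometry in a suitable sense \cite{NS,Na,Me1,Me2}. It is also known that $h$ need not be injective: minimal examples were given by Passeggi and Sambarino \cite{PS} in class $\mathcal C^{3-\epsilon}$, by Wang and Zhang \cite{WZ} in class $\mathcal C^\infty$, and by Wang and Yang \cite{WY} in the analytic class. Being minimal, these have no wandering domain.

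The analytic problem is a separate matter from the smooth one. On the circle, a $\mathcal C^\infty$-homeomorphism with critical points can be a Denjoy counterexample (Hall \cite{Ha}), whereas an analytic homeomorphism cannot (Yoccoz \cite{Y1}). Moreover, wandering domains are usually produced by infinitely many local perturbations, and these are unavailable for analytic maps. Nevertheless, on $\T^2$ the exact analogue of Denjoy's example exists in the analytic class. Here and below, $|\cdot|$ is the maximum norm on $\R^d$ or $\C^d$.

\begin{mainthm}\label{thm:main}
For any $\rho,\delta>0$ there is a real-analytic diffeomorphism $f$ of $\T^2$, semi-conjugate by a map $h$ to a minimal translation by some $\omega$, with the following properties:
\begin{itemize}
\item[(1)] a lift $G$ of $f$ extends holomorphically to $\{z\in\C^2:|\im z|<\rho\}$, where it satisfies $|G(z)-z|\leq\delta$;
\item[(2)] the fiber $K=h^{-1}(0)$ is a closed topological disc, its iterates $f^k(K)=h^{-1}(k\omega)$ are pairwise disjoint, and $\diam f^k(K)\to0$ as $|k|\to\infty$;
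\item[(3)] every other fiber is a single point.
\end{itemize}
In particular, $f$ has Denjoy type and the interior of $K$ is a wandering domain.
\end{mainthm}

\begin{rem}[The minimal set]
The complement of the interiors of the discs $f^k(K)$ is a nowhere dense minimal set of $f$, see \cite{NS,NV}. By (2), it is a Sierpi\'nski carpet in the torus, that is, the complement of a dense union of Jordan domains with disjoint closures and with diameters tending to zero.
\end{rem}

\begin{rem}[Perturbations of other translations]
For $q\in\mathbb N$ and $p\in\Z^2$, the map $z\mapsto(G(qz)+p)/q$ is semi-conjugate by $z\mapsto h(qz)/q$ (with $h$ lifted to $\R^2$) to the minimal translation by $(\omega+p)/q$. Hence every translation of $\T^2$ is a uniform limit, on any given complex strip, of analytic diffeomorphisms of Denjoy type with wandering discs. We do not prescribe the vector $\omega$ itself, and we make no claim on the regularity of $\partial K$.
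\end{rem}

\begin{rem}[Relation with earlier constructions]
A resemblance to \cite{KLNS} is explained in Section \ref{s:idea}. Building an analytic map from its renormalization by gluing and uniformizing goes back, in one variable, to Yoccoz \cite{Y2}. For renormalization of torus maps see Kwapisz \cite{Kw}, and for smooth near-identity maps with a prescribed renormalization see Berger, Gourmelon and Helfter \cite{BGH}. The control of a long passage by a transition map that lives away from the slow region is familiar from the Mather invariant and from parabolic implosion. Our uniformization is an elementary case of the splitting lemmas of Cartan type, compare \cite{Fo}; we prove what we need.
\end{rem}

In Section \ref{s:examples} we introduce the building block of the construction and state a simpler result which holds in every dimension. Its proof is the prototype for that of Theorem \ref{thm:main}.

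\subsection{Basic examples}\label{s:examples}
Fix $d\geq2$. We write $z=(x,y)\in\R\times\R^{d-1}$, and denote by $T_i$ the translation by the $i$-th unit vector $e_i$. Let $\bar\delta\leq1/100$ be a small positive constant depending only on $d$, to be fixed in Section \ref{s:tower}. For $\rho\geq1$ and $0<\delta\leq\bar\delta$, let $\U(\rho,\delta)$ be the set of maps $G=\id+g$ such that $g$ is holomorphic on $\{z\in\C^d:|\im z|<\rho\}$, is $\Z^d$-periodic, is real on $\R^d$, and satisfies $|g|\leq\delta$. We call such a set a \emph{neighborhood}. It is compact for locally uniform convergence. By Cauchy's estimate, its elements are lifts of analytic diffeomorphisms of $\T^d$.

\subsubsection{Bottleneck flow}
Let $\theta\in(0,1/8]$, $\varepsilon>0$ and $\tau\in[0,1]$. Let $s$ be a real trigonometric polynomial of period $1$ with $s(0)=0>s'(0)$, and let $(\varphi^b)_{b\in\R}$ be the flow of $\dot y=s(y)$. We let $s$ and $\varphi^b$ act on $\R^{d-1}$ coordinatewise. Consider the vector field
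\[
V(x,y)=\bigl(a_\tau(x),\ \sin(2\pi x)\,s(y)\bigr),\qquad
a_\tau(x)=\varepsilon\bigl(\tau+(\cos2\pi x-\cos2\pi\theta)^2\bigr),
\]
and its time-one map $M$. For small $\tau$, the orbits spend a long time near $x=\pm\theta$. For $\tau>0$ put
\[
t(x)=\int_0^x\frac{dx'}{a_\tau(x')},\qquad
B(x)=\int_x^{1/2}\frac{\sin2\pi x'}{a_\tau(x')}\,dx',\qquad
P(x,y)=\bigl(\varphi^{B(x)}(y),\ t(x)\bigr).
\]
The function $B$ is even, $1$-periodic and non-negative. Both $N:=t(1)$ and $B(0)$ tend to infinity as $\tau\to0$. We call $\tau\in(0,1]$ a \emph{delay} if $N$ is an integer; there are arbitrarily small delays.

The map $P$ is an analytic diffeomorphism of $\R^d$, and differentiation shows that it sends $V$ to the constant field $e_d$. Thus
\begin{equation}\label{eq:P}
PM=T_dP,\qquad PT_i=T_{i-1}P\quad(2\leq i\leq d),\qquad PT_1=T_d^NP .
\end{equation}
In particular $M^N=T_1$. If $\xi$ denotes the inverse function of $t$, then
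\begin{equation}\label{eq:Pinv}
P^{-1}(u,t)=\bigl(\xi(t),\ \varphi^{-B(\xi(t))}(u)\bigr),\quad
\partial_tP^{-1}=V\circ P^{-1},\quad |B(\xi(t))-B(0)|\leq|t| .
\end{equation}
Let $\xi^0$ be the solution of $\dot x=a_0(x)$ with $\xi^0(0)=0$. It is odd, has positive derivative, and satisfies
\begin{equation}\label{eq:xi}
|\xi(t)|\geq|\xi^0(t)|\quad\text{for all $t$ and all delays}.
\end{equation}

\subsubsection{Reglued bottleneck flow}
We cut the torus along $x=\pm1/2$ and glue it back by a map $G'$, read in the chart $P$. The next proposition says that the result is again an analytic map near the identity, \emph{uniformly in the delay}. It is proved in Section \ref{s:glue}.

\begin{prop}\label{prop:glue}
Let $\U=\U(\rho,\delta)$ be a neighborhood and $\theta\in(0,1/8]$. Let $\varepsilon>0$ be sufficiently small depending on $\U$. Then take any trigonometric polynomial as above, and let $s$ be a sufficiently small positive multiple of it. Then $|V|\leq\delta$ on $\R^d$ for all $\tau\in[0,1]$, and for each $\zeta\in(0,\delta]$ there is a neighborhood $\U'$ with the following property. For every delay $\tau$ and every $G'\in\U'$, there are $G\in\U$ and an analytic diffeomorphism $\Phi$ of $\R^d$ such that
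\begin{itemize}
\item[(a)] $\Phi G=T_d\Phi$, \ $\Phi T_i=T_{i-1}\Phi$ for $2\leq i\leq d$, \ and \ $\Phi T_1=T_d^NG'\Phi$;
\item[(b)] on $\Sigma=\{(x,y)\in\R^d:|x|\leq3/5\}$ we have $\Phi=P\circ A$, where
\[
|A-\id|\leq\zeta,\qquad \|DA-I\|\leq\zeta,\qquad A(0,y)=(0,y).
\]
\end{itemize}
For fixed $\tau$, both $G$ and $\Phi$ depend continuously on $G'$ for locally uniform convergence.
\end{prop}

By (b) we have $\Phi(0)=0$, and the first component $A_1$ of $A$ satisfies
\begin{equation}\label{eq:rel}
|A_1(x,y)-x|\leq\zeta|x|\quad\text{on }\Sigma .
\end{equation}

\subsubsection{Tori of any dimension}
Applying Proposition \ref{prop:glue} infinitely often gives the following theorem, which is proved in Section \ref{s:alld}. Unlike Theorem \ref{thm:main}, it does not describe all the fibers.

\begin{thm}\label{thm:alld}
For every $d\geq2$, every neighborhood $\U(\rho,\delta)$ contains a lift of a real-analytic diffeomorphism of $\T^d$ which is semi-conjugate to a minimal translation and has a fiber with non-empty interior. In particular, this diffeomorphism has a wandering domain.
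\end{thm}

\subsection{Idea of the proofs: anti-diagonal form of the renormalization chart}\label{s:idea}

\subsubsection{Homoclinic returns}
Kiriki, Li, Nakano and Soma \cite{KLNS} study Lyapunov exponents on the wandering rectangles of \cite{GGS} and \cite{CV}. Their starting point is that the derivative of the return map is, exactly or up to a relatively small diagonal entry,
\[
\begin{pmatrix}0&-\lambda^{n}\\ \sigma^{n}&0\end{pmatrix},\qquad 0<\lambda<1<\sigma .
\]
One return contracts only one direction. The product of two returns is diagonal, and each direction has then received the contraction once.

\subsubsection{Renormalization}
A diffeomorphism of Denjoy type has no periodic point, so there is no saddle to return to. A matrix of the same form appears in the chart $\Phi$ which leads from $G$ to its renormalization $G'$. For $d=2$,
\[
DP(0)=\begin{pmatrix}0&e^{s'(0)B(0)}\\ 1/a_\tau(0)&0\end{pmatrix}.
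\]
The lower left entry is the usual magnification in the direction of motion. It is the only entry present on the circle, and it stays bounded as $\tau\to0$. The upper right entry tends to zero. Since the transverse direction of one level is the direction of motion of the next, two consecutive charts contract both directions as strongly as we wish. So an open set stays bounded under all the charts, and this means that it lies in one fiber. It is essential that $\U'$ does not depend on $\tau$: the contraction at one level can then be chosen \emph{after} the magnification at the next.

\subsubsection{The other fibers}
A chart contracts a whole band and not only the intended rectangle, so it may create unwanted fibers. For Theorem \ref{thm:main} we make the bands narrow, and after every second chart we apply a linear automorphism which makes the old bands transverse to the new ones. As in \cite{KLNS}, the deviation from the anti-diagonal form has to be small in a relative sense; this is the role of \eqref{eq:rel}.

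\section{Proof of Proposition \ref{prop:glue}}\label{s:glue}

Put $R=\rho+2$ and define subsets of $\C^d$ by
\begin{align*}
\Sigma_\C&=\{|\re x|<\tfrac23,\ |\im z|<R\},\\
\Omega&=\Sigma_\C\cap(\Sigma_\C-e_1)=\{|\re x+\tfrac12|<\tfrac16,\ |\im z|<R\},\\
\Omega^+&=\{|\re x+\tfrac12|\leq\tfrac14,\ |\im z|\leq R+1\}.
\end{align*}
Take $\varepsilon$ and $s$ so small that $|V|\leq\delta/2$ on $\{|\im z|\leq R+1\}$ for all $\tau\in[0,1]$. Then $M$ is holomorphic on $\{|\im z|<R\}$, and $|M-\id|\leq\delta/2$ there.

\subsection{The gluing map}
On $\Omega^+$ we have $\re\cos2\pi x\leq0$, while $\cos2\pi\theta\geq1/\sqrt2$. Both factors $\cos2\pi x-\cos2\pi\theta\pm i\sqrt\tau$ of $a_\tau/\varepsilon$ therefore have modulus at least $1/\sqrt2$, and
\begin{equation}\label{eq:alow}
|a_\tau|\geq\varepsilon/2\quad\text{on $\Omega^+$, for all }\tau\in[0,1].
\end{equation}
Hence the functions
\[
\tilde t(x)=\int_{-1/2}^x\frac{dx'}{a_\tau(x')},\qquad B(x)=-\int_{-1/2}^x\frac{\sin2\pi x'}{a_\tau(x')}\,dx'
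\]
are holomorphic and bounded on a uniform neighborhood of $\Omega^+$, and they are continuous in $\tau\in[0,1]$, \emph{including} $\tau=0$. They do not depend on $s$. If the multiple $s$ is small enough, then $\varphi^b(y)$ is defined and holomorphic for complex $|b|<\sup|B|+1$ and $|\im y|<R+2$. So
\[
\Xi_\tau(x,y)=\bigl(\varphi^{B(x)}(y),\ \tilde t(x)\bigr)
\]
is holomorphic near $\Omega^+$ and has invertible derivative.

The set $[0,1]\times\Omega^+$ is compact modulo integer translations in $y$. So there are $c,C>0$ and $\rho'\geq1$, independent of $\tau$, such that for every $z\in\Omega^+$ we have $|\im\Xi_\tau(z)|\leq\rho'-1$, and the local inverse of $\Xi_\tau$ at $z$ is defined and $C$-Lipschitz on the ball of radius $c$ about $\Xi_\tau(z)$. For a delay $\tau$, the map $\Xi_\tau-\frac N2e_d$ is the holomorphic extension of $P$, and it has the same two properties.

Let $\U'=\U(\rho',\delta')$, where $\delta'<c$ will be decreased below independently of $\tau$. For $G'\in\U'$, the local inverses define a holomorphic map $j$ on the interior of $\Omega^+$ with
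\[
P(z+j(z))=G'(P(z)),\qquad |j|\leq C\delta'.
\]
It is real at real points and $\Z^{d-1}$-periodic in $y$, and it depends continuously on $G'$ in the supremum norm. On $\R^d$ put
\[
J=P^{-1}T_d^NG'P .
\]
By \eqref{eq:P}, $J$ commutes with $M$, and $J(z)=z+e_1+j(z)$ at the real interior points of $\Omega^+$.

\subsection{Uniformization}
We look for $A=\id+v$ on $\Sigma_\C$ with
\begin{equation}\label{eq:v}
v(z+e_1)-v(z)=j(z+v(z))\quad(z\in\Omega),\qquad v(0,y)=0 .
\end{equation}
Let $\mathcal C$ be the operator of Lemma \ref{lem:app}. Consider the holomorphic maps $v:\Sigma_\C\to\C^d$ which are real at real points, periodic in $y$, and bounded by $1/24$. For $z\in\Omega$, the point $z+v(z)$ lies in the convex set of points of $\Omega^+$ at distance at least $1/24$ from the boundary. There $\|Dj\|\leq24C\delta'$. Hence, for small $\delta'$, the map $v\mapsto\mathcal C[j\circ(\id+v)]$ is a contraction of this complete space into itself. Its fixed point solves \eqref{eq:v}, depends continuously on $G'$, and satisfies $|v|\leq\|\mathcal C\|C\delta'$. We take $\delta'$ so small that
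\[
|v|\leq10^{-4}\min\{\zeta,\varepsilon\}.
\]
By Cauchy's estimate, $\|Dv\|\leq\zeta$ on $\{|\re x|<0.65,\ |\im z|<\rho+1\}$. So $A$ is injective on this set, and its image contains $\{|\re x|<0.64,\ |\im z|<\rho+\frac12\}$. At real points of $\Omega$, equation \eqref{eq:v} reads $AT_1=JA$.

Define $G=A^{-1}MA$ on $\{|\re x|<0.62,\ |\im z|<\rho\}$. It satisfies $|G-\id|\leq\delta$ and commutes with $T_2,\dots,T_d$. At real points with $|x+\frac12|<0.1$,
\[
AGT_1=MAT_1=MJA=JMA=JAG=AT_1G .
\]
So $GT_1=T_1G$ at these points, and hence wherever both sides are defined. Therefore $G$ extends to an element of $\U$.

\subsection{The chart}
Put $\Phi=PA$ on the real strip $|x|<2/3$. At real points of $\Omega$ we have $\Phi T_1=PJA=T_d^NG'\Phi$. So the rule $\Phi T_1^k=(T_d^NG')^k\Phi$, $k\in\Z$, extends $\Phi$ to an analytic local diffeomorphism of $\R^d$, which depends continuously on $G'$. The other relations in (a) hold near $x=0$, and hence everywhere. Item (b) is clear.

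It remains to see that $\Phi$ is bijective. By \eqref{eq:alow} and the bound on $v$, the map $G$ strictly increases $x$ within distance $0.1$ of the hyperplanes $x\in\frac12+\Z$. So $G$-orbits cross these hyperplanes only from left to right. No forward or backward orbit stays in $\{|x|\leq\frac12\}$, because there $A$ conjugates $G$ to $M$, and $M^N=T_1$. By periodicity, the first coordinate of $G^k(z)$ tends to $\pm\infty$ as $k\to\pm\infty$, for every $z$. Thus every orbit of the group generated by $G,T_2,\dots,T_d$ meets $[-\frac12,\frac12]^d$.

By (a), this group preserves the pull-back of the Euclidean metric under $\Phi$. A metric with a cocompact group of isometries is complete. Hence the local isometry $\Phi$ is a covering of $\R^d$, and so a diffeomorphism. \qed

\section{Proof of Theorem \ref{thm:alld}}\label{s:alld}

\subsection{Semi-conjugacies}\label{s:tower}
This subsection is also used for Theorem \ref{thm:main}. Let $S$ be the identity matrix, or else let $d=2$ and
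\begin{equation}\label{eq:S}
S=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad S^{-1}=\begin{pmatrix}1&-1\\-1&2\end{pmatrix}.
\end{equation}
In both cases $\|S^{\pm1}\|\leq3$. Put $\square=[-\frac12,\frac12]^d$.

A \emph{step} is a map $G'\mapsto G$ given by Proposition \ref{prop:glue}, with all its data fixed, including the delay. We call $\Phi$ its \emph{chart}. A \emph{stage} is a map $G_{n+1}\mapsto G_n$ from a neighborhood $\U_{n+1}$ to a neighborhood $\U_n$ which consists of $G_{n+1}\mapsto S^{-1}G_{n+1}S$ followed by $d$ steps. Let $\Phi_{n,1},\dots,\Phi_{n,d}$ be their charts, numbered starting from the step which produces $G_n$, and set
\[
\Theta_n=S\,\Phi_{n,d}\cdots\Phi_{n,1}.
\]
A \emph{factor} of a lift $G$ is a pair $(h,\omega)$, where $h:\R^d\to\R^d$ is continuous, $h-\id$ is $\Z^d$-periodic, and $hG=h+\omega$.

\begin{lem}\label{lem:tower}
Let $\bar\delta$ be small enough, and put $\bar C=2^{2d+5}$. For any sequence of stages $\U_{n+1}\to\U_n$ $(n\geq0)$ there are maps $G_n\in\U_n$ with factors $(h_n,\omega_n)$ such that the $n$-th stage sends $G_{n+1}$ to $G_n$, and
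\begin{equation}\label{eq:hW}
h_n=W_n\,h_{n+1}\,\Theta_n,\qquad \Z^d+\Z\omega_n=W_n(\Z^d+\Z\omega_{n+1})
\end{equation}
for invertible matrices $W_n$ with $\|W_n\|\leq1/2$. The group $\Z^d+\Z\omega_0$ is dense in $\R^d$.

Moreover, the intermediate maps of each stage have factors too. All these factors satisfy $|h-\id|\leq\bar C$, and across each step they are related by
\begin{equation}\label{eq:hL}
h=Lh'\Phi,\qquad \Z^d+\Z\omega=L(\Z^d+\Z\omega')
\end{equation}
with an invertible matrix $L$.
\end{lem}

\begin{proof}
Consider one step $G'\mapsto G$, and suppose that $G'$ has a factor $(h',\omega')$. Since $k\omega'=(G')^k(0)+O(1)$, we have $|\omega'|\leq\bar\delta$. Since $a_\tau\leq\bar\delta$, we have $N\geq1/\bar\delta$. Define an invertible matrix $L$ and a vector $\omega$ by
\[
Le_{i-1}=e_i\quad(2\leq i\leq d),\qquad L(\omega'+Ne_d)=e_1,\qquad \omega=Le_d .
\]
By Proposition \ref{prop:glue}(a), $h=Lh'\Phi$ and $\omega$ form a factor of $G$, and \eqref{eq:hL} holds. Explicitly,
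\[
\omega=\frac{1}{N+\omega'_d}\,(1,-\omega'_1,\dots,-\omega'_{d-1}),\qquad\text{so}\quad|\omega|\leq\frac2N\leq2\bar\delta .
\]
Thus $L$ is within $2\bar\delta$ of the nilpotent matrix $e_1\mapsto e_2\mapsto\cdots\mapsto e_d\mapsto0$. In particular $\|L\|\leq2$, and a product of $d$ such matrices has norm $O(\bar\delta)$. We fix $\bar\delta$ so that this norm is at most $1/6$ and $\bar C\bar\delta\leq1/100$.

For $z\in\square$, the point $\Phi(z)=(u,t)$ satisfies $|u|\leq1$ and $|t|\leq N$. Hence $|L\Phi(z)-z|\leq4$. Since
\[
h-\id=(L\Phi-\id)+L(h'-\id)\Phi
\]
is periodic, its range lies in $[-4,4]^d+L\cdot\operatorname{range}(h'-\id)$.

Now suppose that $G_{n+1}$ has a factor $(h_{n+1},\omega_{n+1})$. Then $S^{-1}G_{n+1}S$ has the factor $(S^{-1}h_{n+1}S,S^{-1}\omega_{n+1})$. Applying the above $d$ times, we get a factor of $G_n$ satisfying \eqref{eq:hW}, with $W_n=L_{n,1}\cdots L_{n,d}S^{-1}$, and
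\[
\sup|h_n-\id|\leq2^{d+2}+\tfrac12\sup|h_{n+1}-\id| .
\]
So the bound $2^{d+3}$ passes from $h_{n+1}-\id$ to $h_n-\id$, and the intermediate factors then satisfy the bound $\bar C$.

For each $m$, start from $G_m^{(m)}=\id$ with the factor $(\id,0)$. Applying the stages, we obtain $G_n^{(m)}$, $h_n^{(m)}$, $\Theta_n^{(m)}$ and $W_n^{(m)}$ for $n<m$. By compactness, along a subsequence of $m$ all the maps $G_n^{(m)}$ and all the translation vectors converge. Then the matrices converge to matrices of the same form, and the intermediate maps and the charts converge by continuity. For $n<l\leq m$,
\[
\bigl|h_n^{(m)}-W_n^{(m)}\cdots W_{l-1}^{(m)}\,\Theta_{l-1}^{(m)}\cdots\Theta_n^{(m)}\bigr|\leq2^{n-l}\bar C .
\]
For fixed $l$, the second map converges locally uniformly along the subsequence. Since $l$ is arbitrary, $h_n^{(m)}$ converges uniformly. All the relations pass to the limit.

Finally, $\Z^d+\Z\omega_0$ contains $W_0\cdots W_{l-1}\Z^d$, which is $2^{-l}$-dense for every $l$.
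\end{proof}

Thus $G_0$ is a lift of an analytic diffeomorphism $f$ which is semi-conjugate to the minimal translation by $\omega_0$. By \eqref{eq:hW} and the bound on $h_l-\id$,
\begin{equation}\label{eq:bounded}
h_n(z)=0\iff\text{the sequence }\bigl(\Theta_{l-1}\cdots\Theta_n(z)\bigr)_{l>n}\text{ is bounded}.
\end{equation}

\subsection{Wandering boxes}
Let $S=I$, and number the steps consecutively by $j=0,1,2,\dots$. In every step take $\theta=1/8$, and let $s_j$ be a positive multiple of $-\sin2\pi y$. Starting from the given neighborhood, apply Proposition \ref{prop:glue} repeatedly, each time to the neighborhood $\U'$ obtained before. This fixes all the data of all the steps \emph{except the delays}. In particular, it fixes
\[
w_j=\tfrac12\xi_j^0(\tfrac18)\in(0,\tfrac14),\qquad R_j=\{(x,y):|x|\leq w_j,\ |y|\leq\tfrac14\}.
\]
The flow $\varphi_j$ attracts $[-\frac13,\frac13]$ to $0$. So we can choose the delay $\tau_j$ so small that
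\[
\varphi_j^b\bigl([-\tfrac13,\tfrac13]\bigr)\subset[-w_{j+1},w_{j+1}]\quad\text{for all }b\geq B_j(0)-\tfrac18 .
\]

Now apply Lemma \ref{lem:tower}. By Proposition \ref{prop:glue}(b) and \eqref{eq:rel}, $A_j(R_j)$ lies in $\{|x|\leq2w_j,\ |y|\leq\frac13\}$. On this set $|t_j(x)|\leq\frac18$ by \eqref{eq:xi}, and $B_j(x)\geq B_j(0)-\frac18$ by \eqref{eq:Pinv}. Hence
\[
\Phi_j(R_j)\subset[-w_{j+1},w_{j+1}]^{d-1}\times[-\tfrac18,\tfrac18]\subset R_{j+1}.
\]
By \eqref{eq:bounded}, $h_0$ vanishes on $R_0$. So the iterates of the projection of $R_0$ lie in the fibers over the distinct points $k\omega_0\in\T^d$. This proves Theorem \ref{thm:alld}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

From now on $d=2$, and $S$ is the matrix \eqref{eq:S}. We choose the stages in Section \ref{s:dyn} and estimate distances inside a fiber in Section \ref{s:key}. In Section \ref{s:trivial} we show that only one orbit is blown up, and in Section \ref{s:disc} that its fibers are discs. We write $\langle u\rangle=\operatorname{dist}(u,\Z)$.

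\subsection{Dynamics}\label{s:dyn}
Let $0<\kappa<r<1/8$. We say that a trigonometric polynomial $s$ with $s(0)=0>s'(0)$ has \emph{type} $(r,\kappa)$ if its zeros adjacent to $0$ are $\pm r$, and its consecutive zeros in $[r,1-r]$ are at most $\kappa$ apart. Such polynomials exist: take $\pm\prod_i\sin\pi(y-y_i)$ with an even number of suitable distinct points $y_i\in[0,1)$. The flow of such an $s$ preserves $[-r,r]$ and $[r,1-r]$, and it moves no point by more than $r$.

\begin{lem}\label{lem:flow}
If $s$ has type $(r,\kappa)$, then for all sufficiently small $\sigma\in(0,\frac12]$,
\[
|u-u'|\leq\sigma\langle u\rangle\quad\Longrightarrow\quad|\varphi^{-b}(u)-\varphi^{-b}(u')|\leq3\kappa\ \text{ for all }b\geq0 .
\]
\end{lem}

\begin{proof}
Suppose first that $\langle u\rangle\leq r/2$; by periodicity, let $|u|\leq r/2$. On $[-\frac34r,\frac34r]$ we have $|s(y)|\geq c|y|$ with some $c>0$. So $u'=\varphi^{b'}(u)$ with $|b'|\leq2\sigma/c$, and the two images differ by at most $2\sigma\sup|s|/c$.

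Otherwise we may assume that $u,u'\in[\frac r4,1-\frac r4]$. There is $b_0$ such that, for $b\geq b_0$, the map $\varphi^{-b}$ is $\kappa$-close on this interval to the nearest point retraction onto $[r,1-r]$. For these $b$ the images differ by at most $2\kappa+\sigma$. For $0\leq b\leq b_0$, the maps $\varphi^{-b}$ are uniformly Lipschitz.
\end{proof}

The $n$-th stage consists of two steps,
\[
S^{-1}G_{n+1}S\longmapsto G_n^*\longmapsto G_n .
\]
The data of the step which produces $G_n^*$ carry a star, so that $\Theta_n=S\Phi_n^*\Phi_n$. We may assume that $\rho\geq1$ and $\delta\leq\bar\delta$. Put $\U_0=\U(\rho,\delta)$, $Q_{-1}=1$ and $r^*_{-1}=1/100$.

Suppose that we have chosen $\U_n=\U(\rho_n,\delta_n)$, a constant $Q_{n-1}\geq1$, and all the data of the earlier stages except the two delays of stage $n-1$. We continue in the following order.

\smallskip
\noindent(C1) Put $\theta_n=1/8$ and take $\varepsilon_n$ as in Proposition \ref{prop:glue} for $\U_n$. This determines $\xi_n^0$. Choose $r_n>0$ and then $r_n^*>0$ so small that
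\begin{equation}\label{eq:r}
\eta_n:=42Q_{n-1}r_n\leq\min\bigl\{r_{n-1}^*,\ \tfrac12\xi_n^0(\tfrac18)\bigr\},\qquad 100Q_{n-1}r_n^*\leq r_n .
\end{equation}
Put $c_n=\frac16\xi_n^0(r_n^*)$. Note that $c_n\leq\delta_nr_n^*$.

\smallskip
\noindent(C2) If $n\geq1$, choose the two delays of stage $n-1$ so small that, with the index $n-1$ omitted,
\begin{equation}\label{eq:delay}
\begin{aligned}
|\varphi^{-B(0)}(u)|&\geq r-\kappa&&\text{if }|u|\geq\tfrac12\xi^{*0}(c_n),\\
|(\varphi^*)^{-B^*(0)}(u)|&\geq r^*-\kappa&&\text{if }|u|\geq c_n .
\end{aligned}
\end{equation}
This is possible because $B(0)$ and $B^*(0)$ tend to infinity as the delays tend to zero. Put
\[
\Lambda_n=\prod_{0\leq j<n}12\Lip(P_j^{-1})\Lip\bigl((P_j^*)^{-1}\bigr).
\]
These Lipschitz constants are finite, since the derivatives are periodic.

\smallskip
\noindent(C3) Put $\kappa_n=\min\{c_n/10,\ 2^{-n}/\Lambda_n\}$. Take $s_n$ of type $(r_n,\kappa_n)$, small enough for Proposition \ref{prop:glue} and with $|s_n|\leq\kappa_n$ on $\R$. With $\zeta_n=\kappa_n$, the proposition gives a neighborhood $\U_n^*=\U(\rho_n^*,\delta_n^*)$. We shrink it so that $\delta_n^*\leq\kappa_n$.

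\smallskip
\noindent(C4) Put $\theta_n^*=r_n/4$. Take $\varepsilon_n^*$, and $s_n^*$ of type $(r_n^*,\kappa_n)$, as in Proposition \ref{prop:glue} for $\U_n^*$. Let $\sigma_n$ satisfy Lemma \ref{lem:flow} for both $s_n$ and $s_n^*$. With $\zeta_n^*=\min\{\delta_n^*,\sigma_n/10\}$, the proposition gives a neighborhood $\U(\rho',\delta')$. Put $\U_{n+1}=\U(3\rho',\delta'/3)$, so that $S^{-1}\U_{n+1}S\subset\U(\rho',\delta')$.

\smallskip
\noindent(C5) On $2\theta_n^*\leq|x|\leq3/5$, the function $B_n^*$ is bounded independently of the delay. So for these $x$, the maps $(\varphi_n^*)^{-B_n^*(x)}$ have a Lipschitz constant $\ell_n\geq1$ which does not depend on the delay. Take $\mu_n\in(0,1]$ with $|\xi_n^{*0}(t)|\geq\mu_n\min\{|t|,1\}$, and put
\[
Q_n=\frac{10\,\ell_n}{\sigma_n\kappa_n\mu_n}.
\]

\smallskip
None of these choices involves the delays of stage $n$, so the induction continues. We take $G_n$, $h_n$ and $\omega_n$ from Lemma \ref{lem:tower}, and let $f$ and $h$ be the maps of $\T^2$ induced by $G_0$ and $h_0$. They satisfy \eqref{eq:semi} with the minimal translation by $\omega=\omega_0$, and item (1) of Theorem \ref{thm:main} holds.

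\subsection{Key lemmas}\label{s:key}
In any step, $A$ is injective on $\Sigma$, its inverse is $2$-Lipschitz, and $A(\Sigma)$ contains $\{|x|\leq0.58\}$. Since $\Phi$ is injective, it follows that
\begin{equation}\label{eq:inv}
\Phi^{-1}(u,t)=A^{-1}P^{-1}(u,t)\in\Sigma\quad\text{whenever }|\xi(t)|\leq0.58 .
\end{equation}

\begin{lem}\label{lem:step}
Consider a step with values in $\U(\rho,\delta)$. Let $z=(x,y)\in\square$ and $z'=(x',y')\in\R^2$ have images $\Phi(z)=(u,t)$ and $\Phi(z')=(u',t')$ with $|t-t'|\leq2\bar C$. Put $b=B(\xi(t))$ and $e=|\varphi^{-b}(u)-\varphi^{-b}(u')|$. Then $z'\in\Sigma$, and
\[
|x-x'|\leq2\zeta+\delta|t-t'|,\qquad|z-z'|\leq2\zeta+\delta|t-t'|+e,
\]
\[
|z-z'|\leq2|P^{-1}(u,t)-P^{-1}(u',t')|\leq2(\delta|t-t'|+e).
\]
\end{lem}

\begin{proof}
We have $|\xi(t')|\leq\frac12+\zeta+2\bar C\delta\leq0.58$, so \eqref{eq:inv} applies. The estimates follow from \eqref{eq:Pinv}, $|V|\leq\delta$ and $|A-\id|\leq\zeta$.
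\end{proof}

Take $z_0\in\square$ and $z_0'\in\R^2$ with $h_0(z_0)=h_0(z_0')$. We follow this pair through the charts. Given $(z_n,z_n')$, define
\begin{itemize}
\item $(z_n^*,z_n^{*\prime})$ by subtracting from $\Phi_n(z_n)$ and $\Phi_n(z_n')$ a common integer vector such that $z_n^*\in\square$;
\item $p_n=\Phi_n^*(z_n^*)$ and $p_n'=\Phi_n^*(z_n^{*\prime})$;
\item $(z_{n+1},z_{n+1}')$ by subtracting from $Sp_n$ and $Sp_n'$ a common integer vector such that $z_{n+1}\in\square$.
\end{itemize}
By \eqref{eq:hL}, each of these pairs lies in one fiber of the corresponding factor. So its two points are at most $2\bar C$ apart, and Lemma \ref{lem:step} applies at every step. We write
\[
z_n=(x_n,y_n),\qquad z_n^*=(x_n^*,y_n^*),\qquad p_n=(u_n,t_n),
\]
\[
\gamma_n=|z_n-z_n'|,\qquad\Delta_n=|p_n-p_n'|\leq3\gamma_{n+1}.
\]
We omit the index $n$ when only one stage is involved.

\begin{lem}\label{lem:size}
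For every $n$ we have $\gamma_0\leq\Lambda_n\gamma_n$, $\gamma_n\leq4r_n$ and $Q_n\Delta_n\leq1/2$.
\end{lem}

\begin{proof}
The first inequality follows from the last estimate of Lemma \ref{lem:step}. The other estimates of that lemma give
\begin{equation}\label{eq:star}
|x^*-x^{*\prime}|\leq2\kappa+\bar\delta\Delta,\qquad|y^*-y^{*\prime}|\leq2\kappa+2r^*+2\Delta,
\end{equation}
and then
\[
\gamma_n\leq2\kappa+\bar\delta|y^*-y^{*\prime}|+|x^*-x^{*\prime}|+2r\leq3r+3\bar\delta\Delta\leq3r_n+\tfrac14\gamma_{n+1}.
\]
Since $(\gamma_n)$ is bounded and $(r_n)$ decreases, we get $\gamma_n\leq4r_n$. Finally, $Q_n\Delta_n\leq12Q_nr_{n+1}\leq r_n^*$ by \eqref{eq:r}.
\end{proof}

In particular, $\Delta\leq\sigma\kappa/(10\ell)$. The next lemma shows that $\gamma_n$ is much smaller than $r_n$ unless the pair is in a special position.

\begin{lem}\label{lem:key}
For every $n$ the following hold.
\begin{itemize}
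\item[(i)] If $|t_n|\geq Q_n\Delta_n$, then $\gamma_n\leq r_n^*$.
\item[(ii)] If $|t_n|\geq Q_n\Delta_n$ and $\langle u_n\rangle\geq Q_n\Delta_n$, then $\gamma_n\leq6\kappa_n$.
\item[(iii)] If $|y_n|\geq2r_n$, then $\gamma_n\leq6\kappa_n$.
\end{itemize}
\end{lem}

\begin{proof}
The first coordinate of $\Phi(z)$ is at distance $|x^*|$ from $\Z$. So Lemmas \ref{lem:flow} and \ref{lem:step} give
\begin{equation}\label{eq:core}
|x^*-x^{*\prime}|\leq\sigma|x^*|\quad\Longrightarrow\quad\gamma_n\leq5\kappa+\bar\delta|y^*-y^{*\prime}| .
\end{equation}
Put $X=\xi^*(t)=A_1^*(z^*)$ and $X'=\xi^*(t')=A_1^*(z^{*\prime})$. By \eqref{eq:rel},
\begin{equation}\label{eq:X}
|X-x^*|\leq\frac{\sigma}{10}|x^*|,\qquad|X'-x^{*\prime}|\leq\frac{\sigma}{10}|x^{*\prime}| .
\end{equation}

(i) We have $Q\Delta\leq\min\{|t|,1\}\leq|X|/\mu$ by \eqref{eq:xi}. Hence $|X-X'|\leq\Delta\leq\sigma|X|/10$. Together with \eqref{eq:X}, this gives the hypothesis of \eqref{eq:core}. By \eqref{eq:star} we have $|y^*-y^{*\prime}|\leq3r^*$. So $\gamma_n\leq5\kappa+3\bar\delta r^*\leq r^*$.

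(ii) In addition, $|u-u'|\leq\Delta\leq\sigma\langle u\rangle$. Lemmas \ref{lem:flow} and \ref{lem:step} for the starred step give $|y^*-y^{*\prime}|\leq6\kappa$. So $\gamma_n\leq6\kappa$ by \eqref{eq:core}.

(iii) The second coordinate of $A(z)$ lies in $[r,1-r]+\Z$, which is invariant under $\varphi$. Hence $|x^*|\geq r$, and so $2\theta^*\leq|X|\leq3/5$. By (C5) and the last estimate of Lemma \ref{lem:step},
\[
|z^*-z^{*\prime}|\leq4\ell\Delta\leq\sigma\kappa\leq\sigma|x^*| .
\]
Again \eqref{eq:core} gives $\gamma_n\leq6\kappa$.
\end{proof}

\subsection{Triviality of the other fibers}\label{s:trivial}

\begin{lem}\label{lem:finite}
If $\gamma_0>6\cdot2^{-m}$, then $h_{m+1}(z_{m+1})=0$.
\end{lem}

\begin{proof}
For $n\geq m$ we have $\gamma_n\geq\gamma_0/\Lambda_n>6\kappa_n$. So items (iii) and (ii) of Lemma \ref{lem:key} give
\begin{equation}\label{eq:bands}
|y_n|<2r_n,\qquad\min\{\langle u_n\rangle,\langle t_n\rangle\}<Q_n\Delta_n\leq3Q_n\gamma_{n+1}\qquad(n\geq m).
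\end{equation}
The last quantity is at most $12Q_nr_{n+1}$. Moreover $z_{n+1}\equiv(2u_n+t_n,\ u_n+t_n)$ modulo $\Z^2$, so $\langle u_n+t_n\rangle=|y_{n+1}|<2r_{n+1}$. Therefore
\begin{equation}\label{eq:near}
\langle u_n\rangle,\ \langle t_n\rangle\leq\eta_{n+1}/3,\qquad|z_{n+1}|\leq\eta_{n+1}\qquad(n\geq m).
\end{equation}

Fix $n\geq m+1$. We show that no integer vector is subtracted in stage $n$. Since $|A_1(z)|\leq2\eta_n\leq\xi^0(\frac18)$, the second coordinate of $\Phi(z)$ has modulus at most $1/8$. Since $|y|<2r$, its first coordinate has modulus at most $4r$. Hence $z^*=\Phi(z)$. It follows that $|u|\leq\frac18+\kappa+r^*<\frac12$. By \eqref{eq:near} and \eqref{eq:r}, $|u|=\langle u\rangle\leq r^*$.

Suppose that $|t|\geq1/2$. Then $\gamma_n\leq r^*$ by Lemma \ref{lem:key}(i). We next locate $z$. From $A^*(z^*)=(P^*)^{-1}(u,t)$ we get
\[
|y^*|\leq r^*+\kappa,\qquad|x^*|\geq\tfrac12|\xi^*(t)|\geq\tfrac12\xi^{*0}(c_{n+1}).
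\]
The point $A(z)=P^{-1}(x^*,y^*)$ has first coordinate $\xi(y^*)$. By \eqref{eq:Pinv} and $|s|\leq\kappa$, its second coordinate is within $\kappa$ of $\varphi^{-B(0)}(x^*)$. Using \eqref{eq:delay}, we conclude that
\[
|x|\leq r^*,\qquad r-3\kappa\leq|y|<2r .
\]
So both coordinates of $S^{-1}z_n=(x-y,\ 2y-x)$ have modulus between $r_n/2$ and $1/2$. But $S^{-1}z_n\equiv p_{n-1}$ modulo $\Z^2$. Hence \eqref{eq:bands} for $n-1$ gives
\[
r_n/2<3Q_{n-1}\gamma_n\leq3Q_{n-1}r_n^*,
\]
contrary to \eqref{eq:r}.

Thus $|t|<1/2$. By \eqref{eq:near} we have $|p_n|\leq\eta_{n+1}/3$, and so $z_{n+1}=Sp_n=\Theta_n(z_n)$. This holds for all $n\geq m+1$, and the lemma follows from \eqref{eq:bounded}.
\end{proof}

The image of $\square$ under each chart is bounded. So the integer vectors subtracted in stages $0,\dots,m$ belong to a finite set which does not depend on the pair. By \eqref{eq:hL} and Lemma \ref{lem:finite}, if $\gamma_0>6\cdot2^{-m}$, then $h_0(z_0)$ lies in a finite subset of $\Z^2+\Z\omega$ which depends only on $m$.

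Since $h_0$ commutes with integer translations, each fiber of $h$ is the injective projection of a fiber of $h_0$. We have therefore shown that every non-trivial fiber of $h$ lies over a point $k\omega$, and that only finitely many fibers have diameter larger than a given positive number. This proves item (3) of Theorem \ref{thm:main}, and all of item (2) except the shape of $K$.

\subsection{The shape of the fiber}\label{s:disc}
Put $K_n=h_n^{-1}(0)$ and $\Psi_n=\Theta_{n-1}\cdots\Theta_0$, so that $K_n=\Psi_n(K_0)$. It remains to show that $K_0$ is a closed disc.

All the charts fix the origin, so $0\in K_0$. Apply Section \ref{s:key} to the pairs $(0,z_0')$ with $z_0'\in K_0$. We find that $K_n\subset[-4r_n,4r_n]^2$ and $\Phi_n(K_n)\subset\Sigma$. By Proposition \ref{prop:glue}(b), it follows that
\begin{equation}\label{eq:Lip}
\Psi_n^{-1}\text{ is $\Lambda_n$-Lipschitz on }K_n,\qquad\text{where }\Lambda_n\kappa_n\leq2^{-n}.
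\end{equation}

The composition of two anti-diagonal charts should be almost diagonal. To make this precise, define
\[
\Pi_n(u,t)=\Bigl(\xi\bigl((\varphi^*)^{-B^*(0)}(u)\bigr),\ \varphi^{-B(0)}\bigl(\xi^*(t)\bigr)\Bigr).
\]
It is a product of two increasing homeomorphisms of $\R$ which fix $0$.

\begin{lem}\label{lem:diag}
If $|p|\leq r_n^*$, then $|\Theta_n^{-1}(Sp)-\Pi_n(p)|\leq5\kappa_n$.
\end{lem}

\begin{proof}
Let $p=(u,t)$ and $(x^*,y^*)=(\Phi^*)^{-1}(p)$. By \eqref{eq:inv}, \eqref{eq:rel} and \eqref{eq:Pinv}, and since $\zeta^*\leq\delta^*\leq\kappa$,
\[
|x^*-\xi^*(t)|\leq\sigma|x^*|,\qquad|y^*-(\varphi^*)^{-B^*(0)}(u)|\leq2\kappa .
\]
In particular $|x^*|,|y^*|\leq2r^*$. The first coordinate $\xi(y^*)$ of $P^{-1}(x^*,y^*)$ is within $\kappa$ of that of $\Pi_n(p)$. Its second coordinate is within $\kappa$ of $\varphi^{-B(0)}(x^*)$, and hence within $4\kappa$ of that of $\Pi_n(p)$ by Lemma \ref{lem:flow}. Finally, \eqref{eq:inv} applies, and $A^{-1}$ moves points by at most $\kappa$.
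\end{proof}

For $0\leq k\leq11$, define the rectangles
\[
R_n^k=\{(x,y):|x|\leq\xi_n(r_n^*)-k\kappa_n,\ |y|\leq r_n-k\kappa_n\}.
\]
Since $r_n\geq\xi_n(r_n^*)\geq6c_n\geq60\kappa_n$, each of them contains $[-3c_n,3c_n]^2$. Put $I_n=[-c_{n+1},c_{n+1}]^2$. By \eqref{eq:r} and \eqref{eq:delay},
\begin{equation}\label{eq:incl}
\begin{gathered}
I_n\subset S^{-1}R_{n+1}^6,\qquad S^{-1}(R_{n+1}^6\cup K_{n+1})\subset[-r_n^*,r_n^*]^2,\\
R_n^1\subset\Pi_n(I_n)\subset\Pi_n\bigl([-r_n^*,r_n^*]^2\bigr)\subset R_n^0 .
\end{gathered}
\end{equation}

\begin{lem}\label{lem:rect}
For every $n$ the following hold.
\begin{itemize}
\item[(i)] $R_n^6\subset\Theta_n^{-1}(R_{n+1}^6)\subset K_n$.
\item[(ii)] Every point of $K_n$ is within $11\kappa_n$ of $R_n^6$.
\item[(iii)] Every point of $\Theta_n^{-1}(R_{n+1}^6)$ is joined to $R_n^6$ by a path in $K_n$ of diameter at most $22\kappa_n$.
\end{itemize}
\end{lem}

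\begin{proof}
(i) By Lemma \ref{lem:diag} and \eqref{eq:incl}, the map $Y=\Theta_n^{-1}S\,\Pi_n^{-1}$ moves the points of $R_n^1$ by at most $5\kappa_n$, and sends them into $\Theta_n^{-1}(R_{n+1}^6)$. Let $z\in R_n^6$. The map $q\mapsto z+q-Y(q)$ sends the closed ball of radius $5\kappa_n$ about $z$ into itself. By Brouwer's theorem, $z=Y(q)$ for some $q\in R_n^1$. This proves the first inclusion for all $n$. The second then follows from \eqref{eq:bounded}.

(ii) Since $K_n=\Theta_n^{-1}(K_{n+1})$, Lemma \ref{lem:diag} and \eqref{eq:incl} show that $K_n$ lies within $5\kappa_n$ of $R_n^0$.

(iii) Write the point as $\Theta_n^{-1}(Sp)$, with $p$ in the convex set $S^{-1}R_{n+1}^6$. Let $\bar p\in I_n$ be obtained by truncating each coordinate of $p$ to $[-c_{n+1},c_{n+1}]$. Along the segment from $p$ to $\bar p$, each coordinate either is constant, or has constant sign and modulus in $[c_{n+1},r_n^*]$. By \eqref{eq:incl}, the image of this segment under $\Pi_n$ has diameter at most $\kappa_n$.

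Inside the rectangle $\Pi_n(I_n)$, join $\Pi_n(\bar p)$ to $R_n^{11}$ by a segment of diameter at most $11\kappa_n$, and pull it back by $\Pi_n$. Altogether we have a path in $S^{-1}R_{n+1}^6$, starting at $p$, whose image under $\Pi_n$ has diameter at most $12\kappa_n$ and ends in $R_n^{11}$. By Lemma \ref{lem:diag} and (i), its image under $\Theta_n^{-1}S$ is the required path.
\end{proof}

We use two classical facts, see \cite[\S50.II and \S61.II]{Ku}. First, a metric continuum is locally connected if, for each $\epsilon>0$, it is a finite union of continua of diameter less than $\epsilon$. Second, if a non-degenerate locally connected continuum in the sphere has no cut point, then each component of its complement is bounded by a Jordan curve.

Put $E_n=\Psi_n^{-1}(R_n^6)$. By Lemma \ref{lem:rect}(i), (ii) and \eqref{eq:Lip}, these are increasing closed discs in the compact set $K_0$, and their union is dense in $K_0$. The union of their interiors is then a connected open subset of the plane which is dense in $K_0$. It stays connected after a point is removed. So $K_0$ is a continuum without cut points.

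By Lemma \ref{lem:rect}(iii) and \eqref{eq:Lip}, every point of $\bigcup_lE_l$ is joined to $E_n$ by a path in $K_0$ of diameter at most $\sum_{l\geq n}22\cdot2^{-l}=44\cdot2^{-n}$. Write $E_n$ as a finite union of connected sets of diameter at most $2^{-n}$. Add to each of them all the paths in $K_0$ of diameter at most $44\cdot2^{-n}$ which meet it, and take closures. This expresses $K_0$ as a finite union of continua of diameter at most $89\cdot2^{-n}$. So $K_0$ is locally connected.

Finally, by \eqref{eq:bounded}, $K_0$ is the intersection of the closed discs $\Psi_n^{-1}(\square)$. Its complement in the sphere is therefore a union of connected sets containing $\infty$, and is connected. By the second fact, this complement is the exterior of a Jordan curve. By the Schoenflies theorem, $K_0$ is a closed disc, and so is its projection $K$. Theorem \ref{thm:main} is proved. \qed

\appendix

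\section{A difference equation on a complex strip}

We solve here the linear equation used in Section \ref{s:glue}, by the standard $\bar\partial$-method for Cousin's problem. For $D=\Omega$ or $D=\Sigma_\C$, let $H(D)$ be the space of bounded holomorphic maps $D\to\C^d$ which are real at real points and $\Z^{d-1}$-periodic in $y$, with the supremum norm.

\begin{lem}\label{lem:app}
There is a bounded real-linear operator $\mathcal C:H(\Omega)\to H(\Sigma_\C)$, depending only on $R$, such that $v=\mathcal Cw$ satisfies
\[
v(z+e_1)-v(z)=w(z)\quad(z\in\Omega),\qquad v(0,y)=0 .
\]
\end{lem}

\begin{proof}
Take a smooth function $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,-0.6]$ and $0$ on $[-0.4,\infty)$. Define a smooth map on $\Sigma_\C$ by
\[
v_0(x,y)=\begin{cases}
-\chi(\re x)\,w(x,y)&\text{on }\Omega,\\
\bigl(1-\chi(\re x-1)\bigr)\,w(x-1,y)&\text{on }\Omega+e_1,\\
0&\text{elsewhere}.
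\end{cases}
\]
Then $v_0(z+e_1)-v_0(z)=w(z)$ on $\Omega$. Put $\psi(x,y)=-\frac12\chi'(\re x)\,w(x,y)$ on $\Omega$, extended by zero. On $\Sigma_\C$, the derivative $\partial v_0/\partial\bar x$ equals $\sum_{k\in\Z}\psi(x-k,y)$. Let
\[
v_1(x,y)=\int\cot\bigl(\pi(x-x')\bigr)\,\psi(x',y)\,dm(x'),
\]
where $m$ is the area measure on the rectangle $|\re x'+\frac12|<\frac16$, $|\im x'|<R$. The kernel is locally integrable and $1$-periodic, with simple poles of residue $1/\pi$ at the integers. So $v_1$ is continuous, $1$-periodic in $x$, holomorphic in $y$, and bounded by a constant times $\sup|w|$. Since $1/(\pi x)$ is a fundamental solution of $\partial/\partial\bar x$, we have $\partial v_1/\partial\bar x=\partial v_0/\partial\bar x$ on $\Sigma_\C$ as distributions.

Hence $v_2=v_0-v_1$ is bounded and holomorphic, and it solves the difference equation. The construction preserves periodicity in $y$ and commutes with complex conjugation. We set $(\mathcal Cw)(x,y)=v_2(x,y)-v_2(0,y)$.
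\end{proof}

\end{document}
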